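# Sharp Relaxation Law for a Weakly Interacting Anderson Chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using the second-Born approximation, Bar Lev and Reichman found that orbital occupations in a disordered fermion chain relax non-exponentially, with a loss of correlation that they fitted to $V^{0.78}f(Vt)$, where $V$ is the interaction. We determine the exponents of this law for the exact dynamics. At every disorder strength, and uniformly in the system size, we prove that the time-averaged loss at infinite temperature is $|V|^{1+o(1)}\min(1,|V|t)$ as $V\to0$. The lower bound holds for all $t\ge1$, including $t\to\infty$. The upper bound holds for every initial Slater determinant of orbitals, up to times $\exp[(\ln 1/|V|)^{1+\gamma}]$ with $\gamma>0$. Relaxation therefore stalls at $t\sim1/|V|$ on a long-lived plateau, whose exponent is exactly one.

---

In one dimension, arbitrarily weak disorder localizes every state of a single particle [1–3]. A gas of non-interacting fermions then never forgets which orbitals were occupied. Interactions allow several particles to exchange energy, and the fate of this memory becomes a many-body problem. Basko, Aleiner and Altshuler [4], and Gornyi, Mirlin and Polyakov [5], argued that localization survives when the interaction is weak.

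Bar Lev and Reichman [6] turned the approximation of Ref. [4] into a real-time calculation. Their correlation function drops on a time of order $1/V$ and then decays very slowly. Its loss collapses onto a form $V^{0.78}f(Vt)$, which they extrapolated to a non-ergodic state. The calculation leaves open whether the exact dynamics has a plateau, how long it lasts, and whether the fractional exponent is real.

Most rigorous work since then expands around decoupled sites. Many-body localization has been derived under an assumption on level attraction [7,8], and for chains with random weak links [9]. Subdiffusive heat transport [10] and non-perturbatively slow dynamics [11,12] are known for strongly disordered chains. The random XXZ chain is localized in fixed energy intervals above its ground state [13], which excludes positive energy density. At fixed hopping, weakly interacting fermions have been compared with free ones for times up to an inverse power of the interaction [14].

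The closest result is that of De Roeck, Huveneers and Prośniak [15], for a classical Klein–Gordon chain with anharmonicity $g$. For each $n$ they bound the decorrelation of the modes by $C_n[g^{c_n}+(g^nt)^2]$, with an unspecified $c_n>0$. Their control of small denominators uses the fact that the mode frequencies are square roots of Anderson eigenvalues. As they point out, it does not apply to sums of the eigenvalues themselves, which is the case that arises for fermions.

In this letter we prove matching upper and lower bounds for the model and the observable of Ref. [6], at arbitrary disorder and with no assumption on the spectrum. To our knowledge, neither the exponent of the plateau nor a quasi-polynomial bound on its lifetime has been established before for this model.

We consider an open chain with an even number $L$ of sites,

$$
\begin{aligned}
H&=H_0+VU,\qquad U=\sum_x\left(n_x-\tfrac12\right)\left(n_{x+1}-\tfrac12\right),\\
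H_0&=-\sum_x\left(c_x^\dagger c_{x+1}+c_{x+1}^\dagger c_x\right)+\sum_xh_x\left(n_x-\tfrac12\right).
\end{aligned}\tag{1}
$$

The $h_x$ are independent and uniform on $[-W,W]$, and $\mathbb E$ denotes their average. Positive constants $C,c$ depend only on $W$ and may change from line to line. The one-particle Hamiltonian is $\mathcal K+h$, where $\mathcal K$ is the hopping. It has simple eigenvalues $\varepsilon_a$ and real normalized eigenvectors $\phi_a$, the orbitals.

Set $f_a=\sum_x\phi_a(x)c_x$ and $Z_a=2f_a^\dagger f_a-1$. Let $|s\rangle$ denote the Slater determinants of orbitals, which are the joint eigenstates of the $Z_a$. The correlation function of Ref. [6] is

$$
\delta\rho(t)=\frac1{4L}\sum_a\mathbb E\,\langle s|Z_a(t)Z_a|s\rangle ,
$$

where the choice of $s$ may depend on the disorder. Its loss is

$$
D_s(t)=1-4\,\delta\rho(t)=\frac1{2L}\sum_a\mathbb E\,\big\|(Z_a(t)-Z_a)|s\rangle\big\|^2. \tag{2}
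$$

We write $D(t)$ for the uniform average of $D_s(t)$ over half-filled determinants, and $\bar D(t)=t^{-1}\int_0^tD(t')\,dt'$. We also set

$$
\lambda=\ln\frac1{|V|},\qquad S(t)=|V|\min(1,|V|t).
$$

**Theorem.** *There is an absolute constant $\gamma>0$ with the following property. For every $W>0$ there is $V_0>0$ such that, for $0<|V|\le V_0$ and all even $L\ge\lambda^4$,*

$$
D_s(t)\le e^{\lambda^{1-\gamma}}S(t)\qquad\text{for every }s\text{ and }1\le t\le T:=e^{\lambda^{1+\gamma}}, \tag{3}
$$

$$
\bar D(t)\ge e^{-C(\ln\lambda)^2}S(t)\qquad\text{for all }t\ge1. \tag{4}
$$

Both prefactors are $|V|^{o(1)}$, and $T$ exceeds every power of $1/|V|$. In particular, $\ln\bar D(t)/\ln|V|\to1$ as $V\to0$, uniformly in $L\ge\lambda^4$ and $1/|V|\le t\le T$.

The form of $S$ has a simple interpretation. A transition with energy mismatch $\omega$ occurs with probability of order $\min(1,V^2t^2,V^2/\omega^2)$, and the integral of this over $\omega$ is of order $S(t)$. That resonances turn second-order effects into first-order ones is a familiar heuristic [16], and they have been examined numerically in this model [17]. A proof must show that mismatches do not accumulate at zero, at any order up to one that grows as $V\to0$. It must also show that resonances with a nonzero matrix element do occur.

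We begin with the first point. The difficulty is that eigenvalues at different energies are correlated [15,18]. For the one-particle Hamiltonian on an interval of $\ell$ sites, define

$$
\Delta_k=\min\Big|\sum_{a\in A}\varepsilon_a-\sum_{a\in B}\varepsilon_a\Big|,
$$

where the minimum runs over disjoint sets with $1\le|A|=|B|\le k$.

**Lemma 1.** *There is an absolute constant $q\ge1$ such that, for integers $k,\nu\ge1$, $\ell\ge C(kν)^q$ and $0<\delta<1$,*

$$
\mathbb P(\Delta_k<\delta)\le e^{C(k\nu)^q}\,\ell^{3k+3}\,\delta^{1-3/\nu}. \tag{5}
$$

We use two published estimates in the proof. The Remez inequality of Brudnyi and Ganzburg [19] states that a polynomial $g$ of degree at most $\kappa$, on a cube in $\mathbb R^K$ with the uniform probability measure, obeys

$$
\mathbb P(|g|\le\sigma)\le4K\,\big(\sigma/\max|g|\big)^{1/\kappa}. \tag{6}
$$

Combes, Germinet and Klein [20, Corollary 2.4] proved that, for nested energy intervals $J_0\subset\dots\subset J_k$,

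$$
\mathbb P\big(J_j\text{ contains at least }j+1\text{ eigenvalues for each }j\big)\le\prod_{j=0}^k\frac{\ell|J_j|}{2W}. \tag{7}
$$

*Proof of Lemma 1.* We write $\mathcal M$ for any positive quantity bounded by $e^{C(k\nu)^q}$ with some absolute $q$. A product of polynomially many such factors, in $k$ and $\nu$, is again of this form.

Label the eigenvalues in increasing order. They are simple, hence smooth in $h$, and $\partial\varepsilon_a/\partial h_y=\phi_a(y)^2$. There are at most $k\ell^{2k}$ pairs $(A,B)$. It therefore suffices to fix one pair, which we may take to have size $k$, and to bound its probability by $\mathcal M\ell^{k+3}\delta^{1-3/\nu}$.

We will construct deformations of the potential that move each selected eigenvalue with velocity $\varepsilon_a^j$. Such deformations change the mismatch while keeping nearby eigenvalues close to each other.

The first step is algebraic. Let $p(E)$ be monic of degree $2k$, with all roots in $J=[-2-W,2+W]$. Consider quadratic forms in two variables $\alpha,\beta$ whose coefficients are real polynomials in $E$ modulo $p$. We identify this space with $\mathbb R^{6k}$ using the basis $E^j\alpha^2,\,E^j\alpha\beta,\,E^j\beta^2$, $0\le j<2k$. Define

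$$
(\tau_h\Phi)(\alpha,\beta)=\Phi\big((h-E)\alpha-\beta,\ \alpha\big),\qquad v_y=\tau_{h_1}\cdots\tau_{h_{y-1}}\alpha^2 .
$$

If $\phi$ solves the Schrödinger equation at a root $E$ of $p$, then $v_y$ evaluated at that root and at $(\alpha,\beta)=(\phi(1),\phi(0))$ equals $\phi(y)^2$. Up to a permutation of blocks, $\tau_h$ is block triangular with diagonal blocks $\pm1$. Thus $|\det\tau_h|=1$. Also $\|\tau_h^{\pm1}\|\le C^k$ for $|h|\le W$.

With $K=24k^2+1$, we claim that for every $p$,

$$
\max_{h\in[-W,W]^K}\det\Gamma\ge\frac1{\mathcal M},\qquad\text{where }\ \Gamma=\sum_{y=1}^K(W^2-h_y^2)\,v_yv_y^\top. \tag{8}
$$

Write $\tau_h=\tau^{(0)}+h\tau^{(1)}+h^2\tau^{(2)}$. Each $\tau^{(i)}$ is a linear combination of $\tau_0$ and $\tau_{\pm W/2}$, with coefficients bounded by $C$. The map $\tau^{(2)}$ retains only the $\alpha^2$ term of a form, and $\tau^{(1)}\alpha^2=-2\alpha(E\alpha+\beta)$. Hence $(-\frac12\tau^{(2)}\tau^{(1)})^j\alpha^2=E^j\alpha^2$. Applying one more $\tau^{(i)}$ gives

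$$
E^j(E\alpha+\beta)^2,\qquad-2E^j\alpha(E\alpha+\beta),\qquad E^j\alpha^2\qquad(0\le j<2k).
$$

These vectors form a basis, with entries bounded by $\mathcal M$ and determinant of modulus $4^k$. Consequently, for every unit vector $e$ there is a product $P$ of between $1$ and $4k$ factors from $\{\tau_0,\tau_{\pm W/2}\}$ such that $|e\cdot P\alpha^2|\ge1/\mathcal M$.

We now choose such products $P_1,\dots,P_{6k}$ successively. At step $i$, take a unit vector $e$ orthogonal to the vectors $P_1\cdots P_j\alpha^2$ with $j<i$. The vector $(P_1\cdots P_{i-1})^\top e$ has norm at least $C^{-24k^3}$. We can therefore choose $P_i$ so that $P_1\cdots P_i\alpha^2$ lies at distance at least $1/\mathcal M$ from the span of its predecessors. This gives a potential with $|h_y|\le W/2$ for which $6k$ of the $v_y$, $y\le K$, have determinant at least $1/\mathcal M$ in modulus. Equation (8) follows.

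The second step makes this nondegeneracy very likely, for all $p$ at once. The degree of $\det\Gamma$ in $h$ is at most $\kappa=6k(4K+2)$. Take $N=\kappa(2k+\nu)$ consecutive blocks of $K$ sites, and put $\sigma=\delta^{1/\nu}$. For fixed $p$, Eqs. (6) and (8) and independence show that all $N$ block determinants are at most $2\sigma$ with probability at most $\mathcal M\sigma^{2k+\nu}$.

The determinants are $\mathcal M$-Lipschitz in the roots of $p$. A net of $\mathcal M\sigma^{-2k}$ points in $J^{2k}$ therefore shows that, except with probability $\mathcal M\delta$, for every $p$ some block has determinant larger than $\sigma$.

Since $\ell\ge2NK$, we can assign to each site $x$ a window of $NK$ consecutive sites that starts at $x$ and runs to the right or to the left. For $y$ in this window, let $v_{x,y}$ be the form expressing $\phi(y)^2$ through $\alpha=\phi(x)$ and $\beta=\phi(x\mp1)$. Set

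$$
\Gamma_x=\sum_{y}(W^2-h_y^2)\,v_{x,y}v_{x,y}^\top .
$$

Each block contributes to $\Gamma_x$ a positive semidefinite matrix $P\Gamma P^\top$ with $|\det P|=1$. So $\det\Gamma_x$ is at least the determinant of each block, and

$$
\mathbb P\big(\det\Gamma_x>\sigma\text{ for all }x\text{ and all }p\big)\ge1-\mathcal M\ell\delta. \tag{9}
$$

The third step constructs the deformations. From now on $p(E)=\prod_{a\in A\cup B}(E-\varepsilon_a)$, which depends on $h$. Wherever all $\Gamma_x$ are invertible, define vector fields $X_1,\dots,X_k$ on $[-W,W]^\ell$ by

$$
(X_j)_y=(W^2-h_y^2)\sum_xv_{x,y}\cdot\Gamma_x^{-1}(E^j\alpha^2),
$$

where the sum is over those $x$ whose window contains $y$. For each $x$, the definition of $\Gamma_x$ gives

$$
\sum_y(W^2-h_y^2)\big[v_{x,y}\cdot\Gamma_x^{-1}(E^j\alpha^2)\big]v_{x,y}=E^j\alpha^2 .
$$

Evaluate this identity on the eigenvector $\phi_a$ and sum over $x$. Since $\sum_x\phi_a(x)^2=1$, we obtain

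$$
X_j\cdot\nabla\varepsilon_a=\varepsilon_a^j\qquad(a\in A\cup B). \tag{10}
$$

Let $\chi=\prod_x\chi_0(\det\Gamma_x/\sigma)$, where $\chi_0$ is a fixed smooth function with values in $[0,1]$, equal to $0$ below $1/2$ and to $1$ above $1$. Because $|\partial\varepsilon_a/\partial h_y|\le1$, the entries of $v_{x,y}$ and $\Gamma_x$ and their first derivatives are bounded by $\mathcal M$. On the support of $\chi$, Cramer's rule bounds $\Gamma_x^{-1}$ by $\mathcal M/\sigma$ and its first derivatives by $\mathcal M/\sigma^2$. The derivatives of $\chi$ are at most $\mathcal M\ell/\sigma$. Hence

$$
|\operatorname{div}(\chi X_j)|\le\mathcal M\ell^2\sigma^{-2}. \tag{11}
$$

The fields $\chi X_j$ are smooth, and their normal components vanish on the boundary of the cube.

The fourth step is an integration by parts. Define

$$
\omega_j=\sum_{a\in A}\varepsilon_a^j-\sum_{a\in B}\varepsilon_a^j,\qquad R^2=\sum_{j=1}^k\omega_j^2,
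$$

so that $\omega_1$ is the mismatch. Newton's identities determine the elementary symmetric functions of $k$ numbers, and their higher power sums, recursively from the first $k$ power sums. Subtracting the recursions for $A$ and for $B$ shows that the coefficients of $\prod_{a\in A}(E-\varepsilon_a)$ and $\prod_{b\in B}(E-\varepsilon_b)$ differ by at most $\mathcal MR$. It follows that

$$
|\omega_j|\le\mathcal MR\quad(j\le2k),\qquad\prod_{b\in B}|\varepsilon_a-\varepsilon_b|\le\mathcal MR\quad(a\in A). \tag{12}
$$

By Eq. (10), $X_j\cdot\nabla\omega_i=i\,\omega_{i+j-1}$, which is at most $\mathcal MR$ in modulus for $i,j\le k$. The field $Y=\chi\sum_j\omega_jX_j/(R^2+\delta^2)$ therefore satisfies

$$
Y\cdot\nabla\omega_1=\frac{\chi R^2}{R^2+\delta^2},\qquad|\operatorname{div}Y|\le\frac{\mathcal M\ell^2\sigma^{-2}}{\sqrt{R^2+\delta^2}} .
$$

Choose a smooth nondecreasing $F$ with $|F|\le2\delta$ and $F'=1$ on $[-\delta,\delta]$. The divergence theorem gives

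$$
\mathbb E\big[F'(\omega_1)\,Y\cdot\nabla\omega_1\big]=-\mathbb E\big[F(\omega_1)\operatorname{div}Y\big].
$$

The integrand on the left is nonnegative. It is at least $1/2$ when $|\omega_1|<\delta$, $\chi=1$ and $R\ge\delta$. Using Eq. (9) and $(R^2+\delta^2)^{-1/2}\le\delta^{-1/\nu}R^{-1+1/\nu}$, we find

$$
\begin{aligned}
\mathbb P(|\omega_1|<\delta)&\le\mathcal M\ell\delta+\mathbb P(R<\delta)+\mathcal M\ell^2\delta\,\sigma^{-2}\,\mathbb E\,(R^2+\delta^2)^{-1/2}\\
&\le\mathcal M\ell^2\delta^{1-3/\nu}\big(1+\mathbb E\,R^{-1+1/\nu}\big).
\end{aligned}\tag{13}
$$

It remains to bound the last moment. Fix $a\in A$, and let $d_1\le\dots\le d_k$ be the distances from $\varepsilon_a$ to the $\varepsilon_b$, $b\in B$. Given $\rho_1\le\dots\le\rho_k\le C$, cover $J$ by $C/\rho_1$ intervals of length $\rho_1$. If $\varepsilon_a$ lies in one of them and $d_j\le\rho_j$, then the $\rho_j$-neighborhood of that interval contains at least $j+1$ eigenvalues. Equation (7) gives

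$$
\mathbb P(d_j\le\rho_j\text{ for all }j)\le(C\ell)^{k+1}\prod_j\rho_j .
$$

Summing over dyadic values of the $\rho_j$ yields $\mathbb E\prod_jd_j^{-1+1/\nu}\le(C\ell)^{k+1}(C\nu)^k$. By Eq. (12), $\mathbb E R^{-1+1/\nu}\le\mathcal M\ell^{k+1}$. Inserting this in Eq. (13) proves the lemma. ∎

We next reduce the dynamics to a neighborhood of one site, which makes the estimates independent of $L$. The only input is the Kunz–Souillard bound [2,3], valid for every $W>0$ and uniformly in $L$:

$$
\mathbb E\,Q(x,y)\le Ce^{-c|x-y|},\qquad Q(x,y)=\sum_a|\phi_a(x)\phi_a(y)|. \tag{14}
$$

Fix $\gamma=1/(5q+3)\le1/8$, and set

$$
n=\lceil2\lambda^{3\gamma}\rceil,\qquad r=\lceil\lambda^2\rceil,\qquad\eta=e^{-\lambda^{3/2}},\qquad\Theta=e^{\lambda^{1-2\gamma}} .
$$

All inequalities below hold once $|V|$ is small enough. Given a site $x_0$, let $I_j$ be the set of sites of the chain within distance $j(r+1)$ of it. Put $\Lambda=I_{n+1}$, so that $\lambda^2\le|\Lambda|\le\lambda^3$. Let $\mathcal G$ be the event

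$$
\sum_{x\in\Lambda}\ \sum_{y:\,|y-x|>r}Q(x,y)\le\eta^3 .
$$

By Eq. (14) and Markov's inequality, $\mathbb P(\mathcal G)\ge1-\eta$.

We say that orbital $a$ *touches* $x$ if $|\phi_a(x)|\ge\eta$. On $\mathcal G$, an orbital that touches $x\in\Lambda$ obeys $\sum_{|y-x|>r}|\phi_a(y)|\le\eta^2$. It therefore touches no site farther than $r$ from $x$. If it touches a site of $I_n$, its restriction to $\Lambda$ solves the eigenvalue equation on $\Lambda$ up to an error of norm $2\eta^2$. Since $Q\le1$ and $\|\phi_a\|_{\ell^1}\ge1$, we also have, for $x\in\Lambda$,

$$
\sum_a|\phi_a(x)|\le\sum_yQ(x,y)\le2r+2,\qquad\sum_{a\text{ not touching }x}\phi_a(x)^2\le(2r+2)\eta. \tag{15}
$$

Truncate $c_x=\sum_a\phi_a(x)f_a$ to the orbitals touching $x$, and call the result $\tilde c_x$. Let $\tilde n_x=\tilde c_x^\dagger\tilde c_x$ and

$$
\tilde U=\frac12\sum_{x,x+1\in\Lambda}\big\{\tilde n_x-\tfrac12,\ \tilde n_{x+1}-\tfrac12\big\}.
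$$

Let $\mathcal A_j$ be the algebra of number-conserving polynomials in the $f_a,f_a^\dagger$ of orbitals touching $I_j$.

Every operator decomposes as $O=\sum_mO_m$, where $O_m$ changes the orbital occupations by the vector $m$. These components are Fourier coefficients under the rotations $f_a\to e^{i\theta_a}f_a$, so they belong to $\mathcal A_j$ whenever $O$ does. They satisfy $[H_0,O_m]=(m\cdot\varepsilon)O_m$. The norm $\|O\|_*=\sum_m\|O_m\|$ is submultiplicative and dominates the operator norm.

**Lemma 2.** *On $\mathcal G$, for $j\le n$ and $O\in\mathcal A_j$,*

$$
[\tilde U,O]\in\mathcal A_{j+1},\qquad\|[\tilde U,O]\|_*\le\lambda^{12}\|O\|_*,\qquad\|[U-\tilde U,O]\|\le\eta^{1/3}\|O\|. \tag{16}
$$

*Proof.* A term of $\tilde U$ commutes with $O$ unless the two share an orbital. In that case both sites of its bond lie in $I_{j+1}$, which gives the first statement. The second follows from $\|\tilde c_x\|_*\le2r+2$ and $|\Lambda|\le\lambda^3$.

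For the third, Eq. (15) gives $\|c_x-\tilde c_x\|^2\le(2r+2)\eta$. The bonds inside $\Lambda$ thus contribute at most $C|\Lambda|\sqrt{r\eta}\,\|O\|$. Any site $y$ of a remaining bond is farther than $r$ from $I_j$. Only orbitals touching $I_j$ contribute to $[c_y,O]$, so

$$
\|[c_y,O]\|\le2\|O\|\,\eta^{-1}\sum_{x\in I_j}Q(x,y),
$$

and likewise for $c_y^\dagger$. On $\mathcal G$, the sum over these $y$ is at most $2\eta^2\|O\|$. ∎

*Proof of the upper bound (3).* Let $\Delta$ be the quantity $\Delta_{2n}$ for the one-particle Hamiltonian restricted to $\Lambda$. Apply Lemma 1 with $k=2n$ and $\nu=\lceil\lambda^{2\gamma}\rceil$. Then $(k\nu)^q=O(\lambda^{1-3\gamma})$, so $\Lambda$ is long enough and the prefactor in Eq. (5) is at most $\Theta$. Since $\delta^{-3/\nu}\le\Theta^3$ for $\delta\ge|V|$,

$$
\mathbb P(\Delta<\delta)\le\Theta^4\delta\qquad\text{for all }\delta\ge|V|. \tag{17}
$$

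Work on $\mathcal G$, and suppose first that

$$
z:=2\lambda^{12}|V|/\Delta\le1/\Theta .
$$

The levels of $\Lambda$ are then at least $|V|$ apart. Each orbital touching $I_n$ is therefore within $C\eta^2/|V|$ of an eigenvector of $\Lambda$, and its energy is within $3\eta^2$ of the corresponding level. By orthogonality, different orbitals correspond to different levels. Every mismatch between two disjoint, nonempty sets of equally many such orbitals, at most $2n$ in each, is consequently at least $\Delta/2$ in modulus.

Let $a$ touch $x_0$. We dress $Z^{(0)}=Z_a\in\mathcal A_0$ by the usual recursion for an integral of motion [21]:

$$
Z^{(j)}=-\sum_{m\ne0}\frac{[\tilde U,Z^{(j-1)}]_m}{m\cdot\varepsilon},\qquad j=1,\dots,n.
$$

Time-reversal symmetry removes the $m=0$ component, as in classical expansions of this kind [15]. Indeed, $\tilde U$ and $Z^{(0)}$ are real symmetric matrices in the basis $|s\rangle$. If $Z^{(j-1)}$ is real symmetric, its commutator with $\tilde U$ is real antisymmetric and has zero diagonal. Dividing by the energy differences makes $Z^{(j)}$ real symmetric again. Hence $[H_0,Z^{(j)}]=-[\tilde U,Z^{(j-1)}]$.

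By induction, $Z^{(j)}\in\mathcal A_j$, and each of its components moves at most $2j$ particles. All denominators are thus at least $\Delta/2$ in modulus, and Eq. (16) gives $\|V^jZ^{(j)}\|_*\le z^j$. The operator $\tilde Z=\sum_{j=0}^nV^jZ^{(j)}$ obeys $\|\tilde Z-Z_a\|\le2z$ and

$$
[H,\tilde Z]=V^{n+1}[\tilde U,Z^{(n)}]+V[U-\tilde U,\tilde Z].
$$

Both $z^n$ and $\eta^{1/3}$ are at most $T^{-2}$, so $\|[H,\tilde Z]\|\le T^{-2}$. For $t\le T$ we conclude that

$$
\|Z_a(t)-Z_a\|\le4z+T^{-1}.
$$

If instead $z>1/\Theta$, the same norm is trivially at most $2\le2\Theta z$. In either case it is also at most $\min(2,\,2\lambda^{12}|V|t)$, because $\dot Z_a=iV[U,Z_a]$. With $\delta_t=\max(|V|,1/t)$, these bounds combine on $\mathcal G$ into

$$
\|Z_a(t)-Z_a\|\le T^{-1}+\frac{\Theta^2|V|}{\max(\delta_t,\Delta)}\qquad(1\le t\le T). \tag{18}
$$

Equation (17) yields

$$
\mathbb E\max(\delta_t,\Delta)^{-2}=\int_{\delta_t}^\infty2\delta^{-3}\,\mathbb P(\Delta<\delta)\,d\delta\le\frac{2\Theta^4}{\delta_t}.
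$$

Now insert $1=\sum_{x_0}\phi_a(x_0)^2$ in Eq. (2). For each $x_0$, the weights $\phi_a(x_0)^2$ sum to one over $a$. The complement of $\mathcal G$ and the orbitals not touching $x_0$ contribute at most $Cr\eta$, by Eq. (15). Therefore

$$
D_s(t)\le C\big(r\eta+T^{-2}+\Theta^8V^2/\delta_t\big).
$$

Since $V^2/\delta_t=S(t)\ge V^2$, this is at most $C\Theta^8S(t)\le e^{\lambda^{1-\gamma}}S(t)$. ∎

The lower bound requires a resonance whose matrix element does not vanish. Such a resonance must be found even when the disorder is weak and the orbitals are far from site-localized. For four real vectors define

$$
u=\sum_x\mathcal W_{12}(x)\,\mathcal W_{34}(x),\qquad\mathcal W_{ij}(x)=\psi_i(x)\psi_j(x+1)-\psi_i(x+1)\psi_j(x). \tag{19}
$$

When the $\psi_j$ are distinct orbitals, $\pm u$ is the matrix element of $U$ that moves two particles from orbitals $3,4$ to orbitals $1,2$. This follows by expanding $c_x^\dagger c_{x+1}^\dagger c_{x+1}c_x$ in orbitals. The expression $u$ is continuous in the $\ell^2$ norms of the four vectors.

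**Lemma 3.** *For every $W>0$ there is a finitely supported potential $h^*$ on $\mathbb Z$, with $|h^*|\le W/2$, for which $\mathcal K+h^*$ has four distinct simple isolated eigenvalues satisfying*

$$
E_1+E_2=E_3+E_4,\qquad|E_j|\ge2+W/4 .
$$

*Their normalized eigenvectors satisfy $u\ne0$, $\psi_j(1)\neq0$ for all $j$, $\psi_1(0)\ne0$, and $\psi_3(0)=\psi_4(0)=0$.*

*Proof.* Take two even functions $h',h''$ with values in $\{0,\pm1\}$ and disjoint finite supports. Let each have a long plateau of value $+1$ and a long plateau of value $-1$ on $x>0$. Consider

$$
h=\tfrac W2\,(h'\cos\theta+h''\sin\theta),\qquad0\le\theta\le\pi .
$$

For every $\theta$, both $h$ and $-h$ have a long well of depth at least $W/\sqrt8$ on $x>0$. A sine-shaped trial function in this well, extended evenly or oddly, has energy below $-2-W/4$. The essential spectrum is $[-2,2]$, so $\mathcal K\pm h$ has an isolated lowest eigenvalue in each parity sector. These eigenvalues are simple and distinct, since the operator is a Jacobi matrix.

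By the Perron–Frobenius theorem, the lowest even eigenvectors $\mathsf e_\pm$ are positive everywhere, and the lowest odd eigenvectors $\mathsf o_\pm$ are positive on $x>0$. Multiplication by $(-1)^x$ transforms $\mathcal K-h$ into $-(\mathcal K+h)$. We can therefore take

$$
\psi_1=\mathsf e_+,\qquad\psi_2=(-1)^x\mathsf e_-,\qquad\psi_3=\mathsf o_+,\qquad\psi_4=(-1)^x\mathsf o_- .
$$

The mismatch $E_1+E_2-E_3-E_4$ is continuous in $\theta$ and odd under $h\to-h$. It vanishes at some $\theta\in[0,\pi]$, which defines $h^*$. Finally,

$$
\begin{aligned}
(-1)^{x+1}\mathcal W_{12}(x)&=\mathsf e_+(x)\mathsf e_-(x+1)+\mathsf e_+(x+1)\mathsf e_-(x)>0,\\
(-1)^{x+1}\mathcal W_{34}(x)&=\mathsf o_+(x)\mathsf o_-(x+1)+\mathsf o_+(x+1)\mathsf o_-(x)\ge0 .
\end{aligned}
$$

The second expression is nonnegative because no bond joins $x<0$ to $x>0$, and it is positive at $x=1$. Thus $u>0$. ∎

*Proof of the lower bound (4).* We first treat $1\le t\le t_1:=\lambda^{-25}/|V|$. Since $L\ge\lambda^4$, for at least half of the sites $x_0$ the interval $\Lambda$ does not reach the ends of the chain. Fix such a site and take it as the origin. We will implant $h^*$ in a core $[-r_0,r_0]$, where $r_0=\lceil C\ln\lambda\rceil$ with a sufficiently large constant.

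Let $\hat h$ be the one-particle Hamiltonian on $\Lambda$ with the potential set to zero in the core. A normalized eigenvector $\phi$ of $\hat h$ with $|E|\ge2+W/8$ obeys $\|(E-\mathcal K)\phi\|\ge W/8$. It therefore has weight at least $1/64$ outside the core.

Spectral averaging [20] bounds the expected spectral weight of an energy interval $J'$ at each random site by $|J'|/2W$. The expected number of eigenvalues of $\hat h$ within $\lambda^{-4}$ of some $E_j$ is thus at most $C|\Lambda|\lambda^{-4}\le1/2$. With probability at least $1/2$ there are none. Fix a potential outside the core for which this is so.

Suppose that $\phi$ is a normalized eigenvector of $\hat h+h^*$ with $|E-E_j|\le\lambda^{-4}/2$. On $\mathbb Z$, the vector $\xi=(\mathcal K-E)^{-1}h^*\phi$ obeys $|\xi(x)|\le Ce^{-c|x|}$, since $E$ lies outside the free band. Restricting $\xi$ to $\Lambda$, we have

$$
(\hat h-E)\xi=h^*\phi+O(e^{-cr_0}),\qquad(\hat h-E)\phi=-h^*\phi .
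$$

Since $\|(\hat h-E)^{-1}\|\le2\lambda^4$, it follows that $\|\phi+\xi\|\le C\lambda^4e^{-cr_0}$. On $\mathbb Z$ this gives

$$
\|(\mathcal K+h^*-E)\phi\|=\|(\mathcal K-E)(\phi+\xi)\|\le C\lambda^4e^{-cr_0}.
$$

The eigenvalue $E_j$ is simple and isolated. With our choice of $r_0$, both $E-E_j$ and $\phi\mp\psi_j$ are therefore $O(\lambda^{-8})$. By orthogonality there is at most one such eigenvector. There is at least one, because the restriction of $\psi_j$ is an approximate eigenvector with error $O(e^{-cr_0})$.

Now let the core potential vary in the range

$$
|h_0-h_0^*|\le\lambda^{-5},\qquad|h_x-h_x^*|\le\lambda^{-6}\quad(0<|x|\le r_0).
$$

The four levels of $\Lambda$ remain isolated by at least $\lambda^{-4}/4$. Their eigenvectors $\psi_j^\Lambda$ stay within $O(1/\lambda)$ of $\psi_j$. Their mismatch is $O(\lambda^{-6})$ at $h_0=h_0^*$, and its derivative with respect to $h_0$ is

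$$
\psi_1(0)^2+\psi_2(0)^2+O(1/\lambda)\in[c,2].
$$

The mismatch therefore crosses zero. It is at most $1/t$ in modulus on an interval of $h_0$ of length at least $\lambda^{-6}/t$. The event $\mathcal E$ defined by all these conditions has probability

$$
\mathbb P(\mathcal E)\ge\frac12\Big(\frac{\lambda^{-6}}{W}\Big)^{2r_0}\frac{\lambda^{-6}}{2Wt}\ge\frac{e^{-C(\ln\lambda)^2}}t. \tag{20}
$$

This is much larger than $\eta$, so $\mathcal E\cap\mathcal G$ satisfies a bound of the same form.

On $\mathcal E\cap\mathcal G$, the four states are close to orbitals of the whole chain. To see this, expand

$$
\psi_j^\Lambda(1)=\sum_a\phi_a(1)\langle\phi_a,\psi_j^\Lambda\rangle .
$$

The left side is bounded away from zero. By Eq. (15), some orbital $a_j$ touching site $1$ has overlap at least $c/r$ with $\psi_j^\Lambda$. This orbital solves the eigenvalue equation on $\Lambda$ up to $2\eta^2$, so its energy is within $Cr\eta^2$ of the level of $\psi^\Lambda_j$. As that level is isolated, $\phi_{a_j}=\pm\psi_j^\Lambda+O(\eta)$. The four orbitals consequently satisfy

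$$
|\omega|\le2/t,\qquad|u|\ge c,\qquad\phi_{a_1}(0)^2\ge c, \tag{21}
$$

where $\omega=\varepsilon_{a_1}+\varepsilon_{a_2}-\varepsilon_{a_3}-\varepsilon_{a_4}$.

Put $Z=Z_{a_1}\in\mathcal A_0$ and $O=[\tilde U,Z]\in\mathcal A_1$. Denote evolution under $H_0$ by a superscript $0$. This evolution preserves $\mathcal A_1$ and the norm $\|\cdot\|_*$, so Lemma 2 gives $\|[U,O^0(t')]\|\le2\lambda^{24}$. By Duhamel's formula, $\|O(t')-O^0(t')\|\le2\lambda^{24}|V|t'$. Using also $\|[U,Z]-O\|\le\eta^{1/3}$, we obtain

$$
\Big\|Z(t)-Z-iV\int_0^t[U,Z]^0(t')\,dt'\Big\|\le\lambda^{24}V^2t^2+2\eta^{1/3}|V|t\le\frac{2|V|t}\lambda. \tag{22}
$$

At least $1/16$ of the half-filled determinants have $a_3,a_4$ occupied and $a_1,a_2$ empty. For such an $s$, let $s'$ be obtained by moving the two particles to $a_1,a_2$. The matrix element of the first-order term in Eq. (22) between $s$ and $s'$ has modulus

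$$
2|Vu|\,\Big|\int_0^te^{i\omega t'}dt'\Big|\ge|Vu|\,t .
$$

This dominates the error, so $\|(Z(t)-Z)|s\rangle\|^2\ge cV^2t^2$. Insert the weights $\phi_a(x_0)^2$ in Eq. (2) as before, and keep only this nonnegative contribution. Equations (20) and (21) give

$$
D(t)\ge e^{-C(\ln\lambda)^2}V^2t\qquad(1\le t\le t_1). \tag{23}
$$

Positivity extends the bound to all later times. The average over half-filled determinants is the normalized trace in that sector. Hence $D(t)=\int(1-\cos\Omega t)\,d\mu(\Omega)$ for a positive measure $\mu$. For $t'\le t$,

$$
1-\cos\Omega t'\le\min\Big(2,\frac{\Omega^2t^2}2\Big)\le C\Big(1-\frac{\sin\Omega t}{\Omega t}\Big).
$$

Integration against $\mu$ gives $\bar D(t)\ge cD(t')$. Taking $t'=\min(t,t_1)$ in Eq. (23), and absorbing $\lambda^{-25}$ into the prefactor, proves Eq. (4). ∎

To summarize, we have determined the weak-coupling relaxation law of the disordered chain (1), up to factors $|V|^{o(1)}$ and at every disorder strength. The loss of correlation grows as $V^2t$ until $t\sim1/|V|$. It then remains of order $|V|$, in time average, at least until $\exp[(\ln1/|V|)^{1+\gamma}]$, and it is not recovered at infinite time. This establishes, for the exact dynamics, the non-exponential decay and the time scale found in Ref. [6]. It also shows that the exponent $0.78$, fitted there for $0.1\le V\le0.4$, cannot describe the exact dynamics as $V\to0$.

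We have not estimated $V_0$, so our result does not contradict that fit in its own range, and we make no claim about solutions of the second-Born equations. Nor have we shown that $\delta\rho(t)$ stays positive as $t\to\infty$ in the infinite chain. That question remains open, as does the existence of an exact scaling function $\lim_{V\to0}|V|^{-1}D(\tau/|V|)$.

---

[1] P. W. Anderson, Phys. Rev. **109**, 1492 (1958).

[2] H. Kunz and B. Souillard, Commun. Math. Phys. **78**, 201 (1980).

[3] M. Aizenman and S. Warzel, *Random Operators* (American Mathematical Society, 2015), Chap. 12.

[4] D. M. Basko, I. L. Aleiner, and B. L. Altshuler, Ann. Phys. (N.Y.) **321**, 1126 (2006).

[5] I. V. Gornyi, A. D. Mirlin, and D. G. Polyakov, Phys. Rev. Lett. **95**, 206603 (2005).

[6] Y. Bar Lev and D. R. Reichman, Phys. Rev. B **89**, 220201(R) (2014), arXiv:1402.0502.

[7] J. Z. Imbrie, J. Stat. Phys. **163**, 998 (2016).

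[8] *A Proof of Many-Body Localization from the Limited Level Attraction Assumption*, arXiv:2612.37679.

[9] *Many-Body Localization in One-Dimensional Spin Chains*, arXiv:2612.43760.

[10] W. De Roeck, L. Giacomin, F. Huveneers, and O. Prośniak, arXiv:2408.04338.

[11] W. De Roeck, F. Huveneers, B. Meeus, and O. A. Prośniak, Physica A **631**, 129245 (2023).

[12] B. T. McDonough, M. Lemm, and A. Lucas, arXiv:2510.11831.

[13] A. Elgart and A. Klein, arXiv:2602.01441.

[14] J. Acuña Flores, J. Henheik, M. Lemm, and D. Toniolo, arXiv:2611.27707.

[15] W. De Roeck, F. Huveneers, and O. A. Prośniak, arXiv:2308.11243.

[16] C. Monthus, arXiv:1705.07570.

[17] J. K. Jiang, F. M. Surace, and O. I. Motrunich, arXiv:2507.03115.

[18] S. Fishman, Y. Krivolapov, and A. Soffer, arXiv:0809.0121; F. Klopp, Commun. Math. Phys. **303**, 233 (2011).

[19] Yu. A. Brudnyi and M. I. Ganzburg, Math. USSR Izv. **7**, 345 (1973).

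[20] J.-M. Combes, F. Germinet, and A. Klein, J. Stat. Phys. **135**, 201 (2009), arXiv:0804.3202.

[21] V. Ros, M. Müller, and A. Scardicchio, Nucl. Phys. B **891**, 420 (2015).
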